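# The figure eight for every odd number of bodies: uniqueness and continuation to the regular polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd $N\ge3$ and every potential $r^{-\alpha}$, $\alpha>0$, we prove that the action of $N$-body choreographies has a unique minimizer among odd loops, up to isometry, in every dimension $d\ge2$. It is a planar figure eight with the full Chenciner–Montgomery symmetry and exactly one double point. We also prove that the symmetric minimizer in a rotating frame is unique and moves continuously from this eight to the regular $N$-gon. This establishes Marchal's conjecture for all odd $N$. No numerical computation is used.

## 1. Introduction

Fix $N=2n+1\ge3$ and $\alpha>0$, and consider
$$X_k''=\sum_{l\ne k}\frac{X_l-X_k}{|X_l-X_k|^{\alpha+2}},\qquad k\in\mathbb Z/N.\tag{1}$$
Newton's law is $\alpha=1$. A *loop* is an $H^1$ function on $\mathbb R/2\pi\mathbb Z$. Put $\delta_k=2\pi k/N$ and $\Delta_jq(t)=q(t+\delta_j)-q(t)$. Sums over $j$ always run from $1$ to $n$.

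A loop $q$ in $\mathbb R^d$ generates the choreography $X_k(t)=q(t+\delta_k)$, whose action per body is
$$A(q)=\int_0^{2\pi}\Big(\frac12|q'|^2+\frac1\alpha\sum_j|\Delta_jq|^{-\alpha}\Big)dt .$$

In a frame rotating with frequency $\Omega\in[0,2)$, a loop $q=(z,x)$ in $\mathbb C\times\mathbb R$ generates the motion
$$X_k(t)=\big(e^{-i\Omega t}z(t+\delta_k),\,x(t+\delta_k)\big).$$
Its action $A_\Omega$ is obtained by replacing $q'$ with $Dq=(z'-i\Omega z,\,x')$. We call $z$ the horizontal part and $x$ the vertical part. Let $\Lambda$ be the space of mean-zero loops satisfying
$$q(t+\pi)=(z(t),-x(t)),\qquad q(-t)=(\overline{z(t)},-x(t)).\tag{2}$$
For $N=3$ this is the symmetry class of Marchal's family $P_{12}$ [Ma].

### Previous results

*Existence.* Chenciner and Montgomery [CM] obtained the eight, for $N=3$ and $\alpha=1$, as a minimizer under a symmetry group $D_6$ of order 12. Collision-free minimizers of eight type for odd $N$ are due to Ferrario and Terracini [FT] and, under topological constraints, to Yu [Y1, Y2]. Yu also proved that his minimizers at $\Omega=0$ are planar and monotone along their axis.

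*Uniqueness.* For $N=3$ and $\alpha=2$, uniqueness is due to Montgomery [Mo]. For $N=3$ and $\alpha=1$, Stavriianov [S] recently gave a computer-assisted proof that the planar $D_6$ minimizer is unique. Chenciner [C, §4.2] asked whether minimizers for the subgroups $D_3$ and $\mathbb Z/6$ have the full symmetry. The theorem of [S] does not cover these larger classes.

*Continuation.* Marchal conjectured that $P_{12}$ joins the Lagrange triangle to the eight. Calleja, García-Azpeitia, Hénot, Lessard and Mireles James [CGHLM] proved this for $N=3$, $\alpha=1$, by computer-assisted continuation of solutions. Uniqueness and continuity of the *minimizers* are posed as questions in [C, §4.2] and [Y2, §2]. For general odd $N$, Chenciner and Féjoz [CF] studied the corresponding family locally near the polygon, and numerically beyond. The conjecture that the $N$-gon continues to the eight for all odd $N$ is stated in [CGLM].

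### New results

**Theorem A.** For every odd $N\ge3$ and every $\alpha>0$ there is an analytic planar loop $\gamma=(x,y)$ with the following properties.

1. It generates a collision-free solution of (1) with centre of mass $0$ and zero angular momentum. Moreover $\gamma(t+\pi)=(-x(t),y(t))$ and $\gamma(\pi-t)=(x(t),-y(t))$.
2. The function $x$ increases strictly on $[-\pi/2,\pi/2]$. On $[0,\pi/2]$, $y$ increases strictly from $0$ and then decreases strictly to $0$. The only double point is $\gamma(0)=\gamma(\pi)=0$.
3. For every $d\ge2$, the minimizers of $A$ among loops in $\mathbb R^d$ with $p(-t)=-p(t)$ are exactly the loops $L\gamma$, where $L:\mathbb R^2\to\mathbb R^d$ is linear and isometric.

Define
$$\mu_k=\sum_j\frac{|e^{ik\delta_j}-1|^2}{|2\sin\delta_j|^{\alpha+2}},\qquad \Omega_*=2-\sqrt{\mu_2/\mu_1}.$$
Since $0<\mu_2<4\mu_1$, we have $0<\Omega_*<2$. For $N=3$, $\Omega_*=1$.

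**Theorem B.** For every odd $N\ge 3$, $\alpha>0$ and $\Omega\in[0,2)$, the action $A_\Omega$ has a minimizer $q_\Omega=(z_\Omega,x_\Omega)$ on $\Lambda$, unique up to the signs $(\pm z_\Omega,\pm x_\Omega)$. It generates a collision-free solution of (1). With suitable signs, $\Omega\mapsto q_\Omega$ is continuous from $[0,2)$ to $C^2$, and:

1. $q_0=(iy,x)$ is the eight of Theorem A.
2. For $0<\Omega<\Omega_*$, $z_\Omega$ runs twice around a convex curve of positive curvature, and $x_\Omega$ increases strictly on $[-\pi/2,\pi/2]$. In this range $q_\Omega$ is nondegenerate in $\Lambda$ and smooth in $\Omega$.
3. For $\Omega_*\le\Omega<2$, $q_\Omega$ is the regular $N$-gon $(Re^{2it},0)$, where $R^{\alpha+2}=\mu_2/(2-\Omega)^2$.

For three bodies we can drop the reflection symmetries, or drop minimality.

**Theorem C.** Let $N=3$, $\alpha>0$ and $d\ge2$.

1. If a loop $p$ in $\mathbb R^d$ satisfies $\sum_kp(t+\delta_k)=0$ and $p(0)=p(\pi)$, then $A(p)\ge A(\gamma)$. Equality holds only for $p=L\gamma$, with $L$ linear and isometric.
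2. Let $\sigma$ be the reflection in a linear hyperplane. Every minimizer of $A$ among loops with $p(t+\pi)=\sigma p(t)$ is $\gamma$, up to an isometry and a time shift.
3. Let an odd planar loop $q$ generate a collision-free solution whose bodies are not collinear for $0<t<\pi/3$. Then $q=L\gamma$ with $L\in O(2)$.

Theorems A(3) and C(2) answer Chenciner's questions on $D_3$ and $\mathbb Z/6$. Theorem B answers his question on $P_{12}$, and proves the conjecture of [CGLM] along the route proposed in [CF].

### Method

We let the bodies move in arbitrarily many dimensions. The action then becomes a convex function of a Gram operator, and collisions are easily excluded. The main work is to show that the minimizer does not use the extra dimensions. This reduces to the simplicity of the lowest eigenvalue of a nonlocal operator, proved in Section 5.

Convexity in the squared distances was used for relative equilibria in [BT] and [CF], and Theorem B(3) is an instance of their argument. The lifting is the standard idea of semidefinite relaxation. Section 4 uses a monotone rearrangement in the spirit of [Y2]. Section 5 was suggested by Connelly's theorem on stresses of convex polygons [Co]. The proofs do not rely on any of the cited results.

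## 2. A quadratic form

Given positive continuous $2\pi$-periodic weights $w_j$, put
$$Q(f)=\int_0^{2\pi}\Big(|Df|^2-\sum_jw_j|\Delta_jf|^2\Big)dt,$$
and write $Q(\cdot,\cdot)$ for the associated real bilinear form. We have $Q(f)=Q_\Omega(z)+Q_0(x)$ for $f=(z,x)$, where $Q_\omega$ is the scalar form with derivative $\partial_t-i\omega$. When $\Omega=0$, we also apply $Q=Q_0$ to loops in any $\mathbb R^d$.

The function $V(s)=s^{-\alpha/2}/\alpha$ is strictly convex, with $V'(s)=-\frac12s^{-1-\alpha/2}$. Suppose that $w_j=s_j^{-1-\alpha/2}$ for positive continuous functions $s_j$. The tangent line inequality gives, for every loop $f$,
$$A_\Omega(f)\ge\Phi(s)+\tfrac12Q(f),\qquad \Phi(s)=\sum_j\int_0^{2\pi}\big(V(s_j)+\tfrac12w_js_j\big)dt.\tag{3}$$
Equality holds if and only if $|\Delta_jf|^2=s_j$ for all $j$.

The Euler–Lagrange equation of $Q$ is
$$D^2f(t)=\sum_j\Big[w_j(t)\big(f(t+\delta_j)-f(t)\big)+w_j(t-\delta_j)\big(f(t-\delta_j)-f(t)\big)\Big].\tag{4}$$
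If $w_j=|\Delta_jf|^{-\alpha-2}$, this is equation (1) for the motion generated by $f$. We use three elementary facts.

**Regularity.** The $N$ translates $f(t+\delta_k)$ of a solution satisfy a linear system of ordinary differential equations. So solutions are $C^2$, form a finite-dimensional space, and are analytic if the weights are. If $\Omega=0$, the sum of the translates has zero second derivative. It therefore vanishes when $f$ has mean zero.

**Compactness.** If the frequencies converge and the weights converge uniformly, an $H^1$-bounded sequence of solutions has a $C^2$-convergent subsequence. Indeed, (4) gives an $H^2$ bound, hence $C^1$ convergence of a subsequence, and then $C^2$ convergence.

**Symmetry.** Let $S_o,S_e,C_o,C_e$ be the closed real spans in $H^1$ of $\sin kt$, respectively $\cos kt$, with $k\ge1$ odd or even. Then
$$\Lambda=(C_e\oplus iS_e)\times S_o.$$
Suppose that
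$$w_j(t+\pi)=w_j(t)=w_j(-t-\delta_j).\tag{5}$$
Then $Q$ is invariant under the two commuting involutions that define (2), and the four scalar spaces are mutually $Q_0$-orthogonal.

If the form is nonnegative on $\Lambda$, or on one of the four scalar spaces, then every $f$ in that space on which it vanishes solves (4). Indeed, $f$ is orthogonal for the form to its own space by Cauchy–Schwarz, to the other symmetry types by invariance, and to constants because it has mean zero.

Finally, put $t_0=(\pi-\delta_1)/2$. Functions in $S_o$ are symmetric about $\pi/2$, so
$$\Delta_1x(t_0)=0\qquad\text{for all }x\in S_o.\tag{6}$$

## 3. The relaxed problem

Fix $\Omega\in[0,2)$. For nonzero even $k$ we have $|k-\Omega|\ge(1-\Omega/2)|k|$. Hence $\|f\|^2=\int|Df|^2$ defines a Hilbert norm on $\Lambda$, equivalent to the $H^1$ norm locally uniformly in $\Omega$.

For a sequence $\mathbf p=(p_r)$ in $\Lambda$ with $\sum_r\|p_r\|^2<\infty$, put
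$$s_j=\sum_r|\Delta_jp_r|^2,\qquad \widehat A_\Omega(\mathbf p)=\frac12\sum_r\|p_r\|^2+\sum_j\int_0^{2\pi} V(s_j)\,dt.$$
The functions $s_j$ are continuous and have the symmetries (5). Let $m(\Omega)=\inf\widehat A_\Omega$. This number is finite, as the single loop $(e^{2it},0)$ shows. As an infimum of continuous functions of $\Omega$, it is upper semicontinuous.

**Proposition 1.** The infimum is attained by a sequence with finitely many nonzero terms. Its functions $s_j$ are positive and analytic. For the weights $w_j=s_j^{-1-\alpha/2}$,
$$Q\ge0\ \text{ on }\Lambda,\qquad Q(p_r)=0\ \text{ for all }r,\qquad \Phi(s)=m(\Omega).$$

*Proof.* Associate with $\mathbf p$ the nonnegative operator $G=\sum_r\langle\cdot,p_r\rangle p_r$, whose trace is $\sum_r\|p_r\|^2$. The three real components of $f\mapsto\Delta_jf(t)$ are bounded functionals, represented by vectors $v_1,v_2,v_3\in\Lambda$. Thus $s_j(t)=\sum_l\langle Gv_l,v_l\rangle$.

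Along a minimizing sequence the traces are bounded. A subsequence of the operators therefore converges in the weak operator topology to some $G\ge0$, and the functions $s_j$ converge pointwise. Fatou's lemma applies both to the trace and to the potential. So $G$ has finite trace, and its spectral decomposition gives a minimizer $\mathbf p$ with mutually orthogonal terms. Since its action is finite, $s_j>0$ almost everywhere.

Append a term $\sqrt\varepsilon f$, with $f\in\Lambda$. Minimality gives
$$\sum_j\int\frac{V(s_j)-V(s_j+\varepsilon|\Delta_jf|^2)}{\varepsilon}\,dt\le\frac12\|f\|^2.$$
By monotone convergence as $\varepsilon\downarrow0$,
$$\sum_j\int w_j|\Delta_jf|^2dt\le\|f\|^2.\tag{7}$$

Take $f=(e^{2it},0)$. Since $N$ is odd, $|\Delta_jf|=2|\sin\delta_j|>0$, so each $w_j$ is integrable. If $s_j(t_1)=0$, Cauchy–Schwarz gives
$$s_j(t)\le|t-t_1|\sum_r\int|\Delta_jp_r'|^2\le C|t-t_1|$$
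near $t_1$, and $w_j$ is not integrable. Hence $s_j>0$ everywhere, and (7) says that $Q\ge0$ on $\Lambda$.

Differentiating with respect to a scalar factor on $p_r$ gives $Q(p_r)=0$. It follows that
$$m(\Omega)=\Phi(s)+\tfrac12\sum_rQ(p_r)=\Phi(s).$$
The $p_r$ are orthogonal solutions of (4), so only finitely many are nonzero. Together, their translates solve an autonomous analytic system of differential equations. So they are analytic. ∎

By (3), a loop $q\in\Lambda$ satisfies
$$A_\Omega(q)=m(\Omega)\iff Q(q)=0\ \text{ and }\ |\Delta_jq|^2=s_j\text{ for all }j.\tag{8}$$
Such a loop minimizes $A_\Omega$ on $\Lambda$ and generates an analytic collision-free solution. To find one, we study the null space of $Q$.

## 4. The vertical part

**Lemma 2.** For the weights of Proposition 1, $Q_0$ is positive on $C_e\setminus\{0\}$. Its null space in $S_o$ has dimension at most one, and any nonzero element of it is strictly monotone on $[-\pi/2,\pi/2]$.

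*Proof.* Let $f$ belong to $S_o$ or to $C_e$. Then $f(\pi-t)=f(t)$ and $|f'|$ is even. Define $f^\sharp\in S_o$ by
$$f^\sharp(t)=\int_0^t|f'|\quad(|t|\le\pi/2),\qquad f^\sharp(\pi-t)=f^\sharp(t).$$
The two functions have the same kinetic integral. We have $|f^\sharp(a)-f^\sharp(b)|\ge|f(a)-f(b)|$ for $a,b\in[-\pi/2,\pi/2]$, and by symmetry for all $a,b$. Hence $Q_0(f)\ge Q_0(f^\sharp)\ge0$.

If $Q_0(f)=0$, both functions solve the scalar equation (4) with $D=\partial_t$, so both are analytic. Their derivatives have equal squares, so $f'=\pm(f^\sharp)'$ with a fixed sign.

For $f\in C_e$ the left side is odd and the right side even, so $f=0$. For $f\in S_o$ we get $f=\pm f^\sharp$, which by analyticity is zero or strictly monotone on $[-\pi/2,\pi/2]$. In particular, $f\mapsto f(\pi/2)$ is injective on the null space. ∎

## 5. The horizontal part

In this section $0<\Omega<2$, and the $w_j$ are arbitrary positive continuous $\pi$-periodic weights. Functions are complex valued and defined on $\mathbb T=\mathbb R/\pi\mathbb Z$. We write $D=\partial_t-i\Omega$, and $Q$ denotes $Q_\Omega$ with the integral taken over $\mathbb T$. Put $u\wedge v=\operatorname{Im}(\bar uv)$.

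Let $E$ be the mean-zero subspace of $H^1(\mathbb T,\mathbb C)$. Let $\lambda>0$ be the largest number for which the form with weights $\lambda w_j$ is nonnegative on $E$. Its nonzero null vectors in $E$ are the *ground states*. They exist because $H^1$ embeds compactly in $L^2$, and they solve (4) with weights $\lambda w_j$.

Call $z\in C^2(\mathbb T)$ *star-shaped* if
$$z=\rho e^{i\psi},\qquad\rho>0,\qquad\psi'>0,\qquad\psi(t+\pi)=\psi(t)+2\pi.$$

**Proposition 3.** The ground states are the nonzero complex multiples of a single function $z$. It is star-shaped and satisfies $z'\wedge z''>0$.

We first prove an inequality for star-shaped solutions, and then deform the weights to constants.

### 5.1 An inequality for star-shaped solutions

Let $z$ be star-shaped. We may use $\psi$ as a coordinate on $\mathbb T$. Put
$$B(h)=\int_0^{2\pi}\big(|h_\psi|^2-|h|^2\big)d\psi .$$

A *chord* is a pair $(t,j)\in\mathbb T\times\{1,\dots,n\}$. Give the set of chords the measure $d\nu=w_j(t)\,dt$. The endpoints $t$ and $t+\delta_j$ are distinct in $\mathbb T$, since $N$ is odd. Name them $a,b$ so that $\psi$ increases by an angle $\theta\in(0,\pi]$ along the forward arc $I$ from $a$ to $b$. Subscripts $a,b$ denote values at these points. Thus $z_a\wedge z_b=\rho_a\rho_b\sin\theta\ge0$.

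Define
$$\ell=\rho^2(\psi'-\Omega),\qquad P(u)=\int\mathbf 1_I(u)\,z_a\wedge z_b\,d\nu\ \ge0,$$
$$J=\frac1{2\pi}\int(\ell-P)\,d\psi=\frac1{2\pi}\Big(\int\ell\,d\psi-\int\rho_a\rho_b\,\theta\sin\theta\,d\nu\Big).$$
Here $\theta$ is the unoriented angle between $z(t)$ and $z(t+\delta_j)$. So $J$ depends continuously on $(z,w)\in C^1\times C^0$.

**Lemma 4.** Let $z$ be a star-shaped solution of (4). Then $\ell=J+P$ almost everywhere, and for all $f\in H^1(\mathbb T,\mathbb C)$,
$$Q(f)\ge\Omega\int_0^{2\pi}\rho^2\,|(f/z)_\psi|^2\,d\psi+J\,B(f/\rho).\tag{9}$$
Moreover $J\,B(1/\rho)<0$. In particular $J\ne0$.

*Proof.* Note that $\bar zDz=\rho\rho'+i\ell$. For smooth real $\varphi$, testing (4) against $i\varphi z$ gives
$$0=Q(z,i\varphi z)=\int\ell\varphi'\,dt-\int(\varphi_b-\varphi_a)\,z_a\wedge z_b\,d\nu=\int(\ell-P)\varphi'\,dt .$$
So $\ell-P$ is constant almost everywhere, and the constant is $J$.

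Write $f=gz=h\rho$, so that $h=ge^{i\psi}$. Since $z$ is a solution,
$$Q(f)=Q(gz)-Q(z,|g|^2z).$$
Expanding the right side gives $Q(f)=K-W$, where
$$K=\int\big(\rho^2|g'|^2+2\ell\operatorname{Im}(\bar gg')\big)dt,$$
$$W=\int\rho_a\rho_b\Big[(|h_a|^2+|h_b|^2)\cos\theta-2\operatorname{Re}(\bar h_ah_b)\Big]d\nu .$$
We have $\rho^2\psi'=\Omega\rho^2+\ell$ and $|h_\psi|^2-|h|^2=|g_\psi|^2+2\operatorname{Im}(\bar gg_\psi)$. Therefore
$$K=\Omega\int\rho^2|g_\psi|^2d\psi+\int\ell\,\big(|h_\psi|^2-|h|^2\big)d\psi .$$

For each chord,
$$(|h_a|^2+|h_b|^2)\cos\theta-2\operatorname{Re}(\bar h_ah_b)\le\sin\theta\int_I\big(|h_\psi|^2-|h|^2\big)d\psi.\tag{10}$$
For $\theta=\pi$ this reads $-|h_a+h_b|^2\le0$. For $\theta<\pi$, Wirtinger's inequality shows that the integral, with fixed endpoint values, is minimized by the solution of $h_{\psi\psi}+h=0$. Measuring $\psi$ from $a$, that solution is
$$\frac{h_a\sin(\theta-\psi)+h_b\sin\psi}{\sin\theta},$$
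and integration by parts shows that it gives equality in (10).

By (10) and Fubini's theorem, $W\le\int P\,(|h_\psi|^2-|h|^2)\,d\psi$. Since $\ell-P=J$, this proves (9).

Finally take $f=1$. Then $Q(1)=\pi\Omega^2$ and $\rho^2|(1/z)_\psi|^2=|z_\psi|^2/\rho^2\ge1$. So (9) gives
$$J\,B(1/\rho)\le\pi\Omega^2-2\pi\Omega<0.\qquad∎$$

**Lemma 5.** Let $z\in E$ be a star-shaped solution of (4) with $J>0$. Then $Q\ge0$ on $E$, with null space $\mathbb Cz$.

*Proof.* By (9), it suffices to show that $B(h)\ge0$ whenever $h=f/\rho$ with $f\in E$. This is a form of Minkowski's inequality for mixed areas. Here is a direct proof.

Regard $\kappa=\rho/\psi'>0$ as a function of $\psi$. Since $z$ and $f$ have mean zero,
$$\int\kappa e^{i\psi}d\psi=0,\qquad\int\kappa h\,d\psi=0 .$$
By the first identity, the function
$$\eta(\psi)=\int_0^\psi\sin(\psi-u)\kappa(u)\,du$$
is $2\pi$-periodic. It solves $\eta_{\psi\psi}+\eta=\kappa$ and is positive for $0<|\psi|\le\pi$. Hence $B(\eta)=-\int\kappa\eta\,d\psi<0$.

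By the second identity, $h$ is $B$-orthogonal to $\mathbb C\eta$. Choose $c\in\mathbb C$ with $\int(h-c\eta)\,d\psi=0$. Wirtinger's inequality gives
$$0\le B(h-c\eta)=B(h)+|c|^2B(\eta)\le B(h).\qquad∎$$

### 5.2 Proof of Proposition 3

Consider the weights $w_j^\tau=1-\tau+\tau w_j$ for $0\le\tau\le1$. The corresponding number $\lambda(\tau)$ is continuous, because nearby weights have ratios uniformly close to $1$. By compactness, $H^1$-normalized ground states at parameters $\tau_k\to\tau$ have a subsequence converging in $C^2$ to a ground state at $\tau$.

Call a ground state *good* if it is star-shaped, $z'\wedge z''>0$, and $J>0$. Here $J$ is computed with the weights $\lambda(\tau)w_j^\tau$. Let $\mathcal T$ be the set of parameters that admit a good ground state. By Lemma 5, for $\tau\in\mathcal T$ all ground states are multiples of one another, so all are good. It suffices to prove that $\mathcal T=[0,1]$.

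*The set $\mathcal T$ contains $0$.* For unit weights the form is diagonal in the basis $e^{ikt}$, with $k$ even and nonzero. The sum $\sum_j|e^{ik\delta_j}-1|^2$ equals $N$ if $N\nmid k$, and $0$ otherwise. Also $|k-\Omega|$ is smallest only at $k=2$. So $e^{2it}$ is a ground state. It has $B(1/\rho)=-2\pi$, so $J>0$ by Lemma 4.

*The set $\mathcal T$ is open.* Suppose that $\tau_k\notin\mathcal T$ and $\tau_k\to\tau\in\mathcal T$. A subsequence of normalized ground states converges in $C^2$ to a good one. The conditions defining goodness are open, which is a contradiction.

*The set $\mathcal T$ is closed.* Let good ground states $z_k$ converge in $C^2$ to a ground state $z$. Each $z_k$ is a simple, positively oriented closed curve of positive curvature, so it bounds a convex body. It also has $\ell\ge J>0$, by Lemma 4. Passing to the limit,
$$z\wedge z'\ge\Omega|z|^2,\qquad z'(t)\wedge\big(z(u)-z(t)\big)\ge0\quad\text{for all }t,u.\tag{11}$$

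Since $z\not\equiv0$, the first inequality shows that $z$ is not contained in a line through $0$. As $z$ has mean zero, $0$ is then interior to its convex hull. So for large $k$ the convex hulls of the $z_k$ contain a fixed disc about $0$. Each $z_k$ lies on the boundary of its hull, so $|z_k|$ is bounded below uniformly.

It follows that $z$ never vanishes and has winding number one. By (11), $\psi'\ge\Omega$, so $z$ is star-shaped. By continuity $J\ge0$, and Lemma 4 gives $J>0$.

It remains to check the curvature. By (4), $z''-2i\Omega z'-\Omega^2z$ is a positive combination of vectors $z(u)-z(t)$. Hence (11) gives
$$z'\wedge z''\ge2\Omega|z'|^2-\Omega^2\rho^2\psi'\ge\Omega\rho^2\psi'(2\psi'-\Omega)>0.$$
So $z$ is good. ∎

## 6. Proofs of Theorems A and B

Unless stated otherwise, $Q$ now has the weights of Proposition 1.

### Step 1. Existence and uniqueness for $0<\Omega<2$

By (5), the antilinear involution $f(t)\mapsto\overline{f(-t)}$ preserves the line of ground states in Proposition 3. So this line is spanned by some $\zeta\in C_e\oplus iS_e$. Since $Q_\Omega(\zeta)\ge0$, we have $\lambda\ge1$.

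The horizontal and vertical parts of each $p_r$ are separately null for $Q$. By (6) and $s_1(t_0)>0$, some horizontal part is nonzero. Thus $\lambda=1$. With Lemma 2, the null space of $Q$ in $\Lambda$ is therefore
$$\mathbb R\zeta\times\mathbb R\xi,$$
where $\xi\in S_o$ may be zero.

Write $p_r=(a_r\zeta,b_r\xi)$ and put
$$q_\Omega=(a\zeta,b\xi),\qquad a^2=\sum_r a_r^2,\qquad b^2=\sum_r b_r^2.$$
This loop satisfies the right side of (8), so it is a minimizer.

By (8), any other minimizer is $(\tilde a\zeta,\tilde b\xi)$ and has the same mutual distances. Evaluating at $t_0$ gives $\tilde a^2=a^2$. If $\xi\neq0$, then some $\Delta_j\xi\not\equiv0$, because $Q_0(\xi)=0$. Hence $\tilde b^2=b^2$ in that case. This proves uniqueness up to signs.

Choose the sign with $z_\Omega(0)>0$. Then $\psi$ can be taken odd, with $\psi(\pi/2)=\pi$, so $\operatorname{Im}z_\Omega>0$ on $(0,\pi/2)$. Since the curve is strictly convex, $\operatorname{Im}z_\Omega$ first increases and then decreases on $[0,\pi/2]$. By Lemma 2 we can thus normalize $q_\Omega$ uniquely by
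$$\operatorname{Im}z\ge0\ \text{ on }[0,\pi/2],\qquad x\text{ nondecreasing on }[-\pi/2,\pi/2].\tag{12}$$

### Step 2. Limits

Let $\Omega_k\to\Omega\in[0,2)$, with $\Omega_k>0$. The loops $q_{\Omega_k}$ are bounded in $H^1$. A subsequence converges weakly and uniformly to some $q\in\Lambda$ satisfying (12). By lower semicontinuity of the action and upper semicontinuity of $m$,
$$A_\Omega(q)\le\liminf m(\Omega_k)\le m(\Omega).$$
So $q$ satisfies (8) and is collision-free. The weights therefore converge uniformly, and the convergence holds in $C^2$.

For $\Omega>0$, Step 1 gives $q=q_\Omega$. This proves continuity on $(0,2)$. For $\Omega=0$, it shows that $\min_\Lambda A_0=m(0)$. Let $q_0$ be one such limit.

### Step 3. The polygon

Let $q^\circ=(Re^{2it},0)$, with $R$ as in Theorem B. Let $Q^\circ$ be the form with the constant weights $|\Delta_jq^\circ|^{-\alpha-2}$. It is diagonal in Fourier modes, with coefficients
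$$(k-\Omega)^2-(2-\Omega)^2\frac{\mu_k}{\mu_2}\quad\text{(horizontal)},\qquad k^2-(2-\Omega)^2\frac{\mu_k}{\mu_2}\quad\text{(vertical)}.$$
In particular $Q^\circ(q^\circ)=0$. So (3) reads
$$A_\Omega(f)\ge A_\Omega(q^\circ)+\tfrac12Q^\circ(f).$$

For nonzero integers $l$, we have $\mu_{lk}\le l^2\mu_k$ and $|2l-\Omega|\ge|l|(2-\Omega)$. Hence the horizontal coefficients with $k$ even and nonzero are nonnegative. If $\Omega\ge\Omega_*$, the vertical coefficients are nonnegative too, so $q_\Omega=q^\circ$.

Now let $0\le\Omega<\Omega_*$ and suppose that $x_\Omega=0$. Then $Q^\circ(q_\Omega)\ge0$, so minimality forces equality in the last inequality. Thus $q_\Omega$ has the same mutual distances as $q^\circ$, and $Q=Q^\circ$. But $Q^\circ$ is negative on $(0,\sin t)$, which contradicts Proposition 1. Hence $x_\Omega\ne0$, and by Lemma 2 it increases strictly on $[-\pi/2,\pi/2]$.

### Step 4. Proof of Theorem A

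Let $\Omega=0$ and write $q_0=(c+iy,x)$, with $c\in C_e$, $y\in S_e$ and $x\in S_o$. We have
$$0=Q(q_0)=Q_0(c)+Q_0(y)+Q_0(x),$$
and each term is nonnegative. Lemma 2 gives $c=0$. Put $\gamma=(x,y)$.

This loop generates an analytic collision-free solution with centre of mass $0$ and the stated symmetries. Its angular momentum $\sum_k(\gamma\wedge\gamma')(t+\delta_k)$ is constant and odd in $t$, so it vanishes. This proves (1).

By (6) and the absence of collisions, $y\not\equiv0$. By Steps 1 and 2, $y$ is first nondecreasing and then nonincreasing on $[0,\pi/2]$, and it vanishes at both ends. Analyticity makes the monotonicity strict. So the zeros of $y$ are exactly the multiples of $\pi/2$.

Suppose that $\gamma(t)=\gamma(u)$ with $t\ne u$ modulo $2\pi$. The monotonicity of $x$ gives $u=\pi-t$. Then $y(t)=-y(t)=0$, which forces $\{t,u\}=\{0,\pi\}$. This proves (2).

For (3), let $p$ be an odd loop in $\mathbb R^d$. Its coordinates lie in $S_o\oplus S_e$, where $Q_0\ge0$. By inequality (3), $A(p)\ge m(0)=A(\gamma)$. Every $L\gamma$ attains this value.

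Conversely, suppose that $A(p)=A(\gamma)$. Then $p$ solves (4), so it is analytic and has centre of mass $0$. It has the same mutual distances as $\gamma$, and hence the same kinetic integral. Write $p_k(t)=p(t+\delta_k)$ and $\gamma_k(t)=\gamma(t+\delta_k)$.

The analytic function $\gamma_0\wedge\gamma_1$ is nonzero at $\pi/2$, since $\delta_1$ is not a multiple of $\pi/2$. So it has finitely many zeros. Centred configurations with the same mutual distances have the same Gram matrix. Away from those zeros there is therefore a smooth family of linear isometries $L(t):\mathbb R^2\to\mathbb R^d$ with $p_k=L\gamma_k$ for all $k$. Then
$$\sum_k|p_k'|^2=\sum_k|\gamma_k'|^2+\sum_k|L'\gamma_k|^2+2\sum_k\gamma_k'\cdot L^TL'\gamma_k.$$
The matrix $L^TL'$ is antisymmetric, so the last sum is a multiple of the angular momentum of $\gamma$ and vanishes. Integrating gives $L'=0$. Thus $p=L\gamma$ with constant $L$ on an interval, and everywhere by analyticity. ∎

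### Step 5. End of the proof of Theorem B

By (8) and Lemma 2, every minimizer of $A_0$ on $\Lambda$ has $\operatorname{Re}z=0$. It is therefore an odd planar minimizer, equal to $L\gamma$ with $L\in O(2)$. The first symmetry in (2) forces $L$ to be diagonal. This gives uniqueness up to signs at $\Omega=0$. The normalization (12) identifies every limit in Step 2 with $q_0$, so the family is continuous at $0$.

Let $0<\Omega<\Omega_*$. The Hessian of $A_\Omega$ at $q=q_\Omega$ is
$$Q(f)+(\alpha+2)\sum_j\int|\Delta_jq|^{-\alpha-4}\,(\Delta_jq\cdot\Delta_jf)^2\,dt .$$
Both terms are nonnegative on $\Lambda$. If they vanish, then $f=(az_\Omega,bx_\Omega)$ for some real $a,b$, and
$$a|\Delta_jz_\Omega|^2+b(\Delta_jx_\Omega)^2=0\qquad\text{for all }j.$$
Evaluating at $t_0$ gives $a=0$, and then $b=0$. The Hessian is the identity plus a compact operator, so it is invertible. The implicit function theorem and continuity give smooth dependence on $\Omega$. ∎

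## 7. Proof of Theorem C

Here $N=3$ and $\Omega=0$.

**Part 1.** Use the weights of $\gamma$. Each coordinate of $p$ has no harmonics divisible by $3$. Decompose it along $S_o,S_e,C_e,C_o$, and let $g$ be its $C_o$ part. The form $Q_0$ is nonnegative on the first two spaces and positive on $C_e\setminus\{0\}$. We claim that $Q_0(g)>0$ unless $g=0$.

The condition $p(0)=p(\pi)$ gives $g(0)=0$. The zero-sum condition and evenness give $g(\pm2\pi/3)=0$. Since $g(t+\pi)=-g(t)$, the function $g$ vanishes at all multiples of $\pi/3$. Hence
$$\tilde g(t)=\operatorname{sign}(\sin3t)\,g(t)$$
belongs to $S_e$. The sign factor has period $2\pi/3$, so $Q_0(g)=Q_0(\tilde g)\ge0$.

If equality holds, $\tilde g$ solves (4). An odd solution $f$ of (4) has zero sum, so
$$f(0)=0,\quad f(-\delta_1)=-f(\delta_1),\quad f'(-\delta_1)=f'(\delta_1),\quad f'(0)=-2f'(\delta_1).$$
It is therefore determined by $f(\delta_1)$ and $f'(\delta_1)$. Thus the odd solutions are spanned by $x$ and $y$, and $\tilde g$ is a multiple of $y$. Since $y(\pi/3)\ne0=\tilde g(\pi/3)$, we get $g=0$. This proves the claim.

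So $Q_0(p)\ge0$, with equality only if $p$ is odd. Inequality (3) and Theorem A(3) finish the proof.

**Part 2.** The class contains an isometric copy of $\gamma$. For $p$ in the class, put $c(t)=\frac13\sum_kp(t+\delta_k)$. Then $\tilde p=p-c$ is in the class, and
$$A(p)=A(\tilde p)+\tfrac12\int|c'|^2dt.$$
The coordinate of $\tilde p$ normal to the hyperplane changes sign under $t\mapsto t+\pi$, so it vanishes at some $t_1$. Then $\tilde p(t_1)=\tilde p(t_1+\pi)$. By Part 1, a minimizer has constant $c$ and $\tilde p(t)=L\gamma(t-t_1)$.

**Part 3.** Since $q$ is odd, its solution has centre of mass $0$ and zero angular momentum. Let $Q^q$ be the form with weight $|\Delta_1q|^{-\alpha-2}$. As $Q^q(q)=0$, inequality (3) gives
$$A(\gamma)\ge A(q)+\tfrac12Q^q(\gamma).$$
By Theorem A(3), it suffices to prove $Q^q(f)\ge0$ for $f=x$ and $f=y$.

Let $\Pi\subset\mathbb R^3$ be the plane of vectors with zero sum. Define $F(t)\in\Pi$ and $M(t):\mathbb R^2\to\Pi$ by
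$$F(t)=\big(f(t+\delta_k)\big)_k,\qquad M(t)v=\big(v\cdot q(t+\delta_k)\big)_k.$$
Equation (1) reads $M''=-UM$, where $U(t)$ is the symmetric operator given by
$$F\cdot UF=\sum_{k<l}\frac{(F_k-F_l)^2}{|q(t+\delta_k)-q(t+\delta_l)|^{\alpha+2}}.$$
By hypothesis $M$ is invertible on $(0,\pi/3)$. Zero angular momentum means that $M^TM'$ is symmetric. Oddness gives
$$Q^q(f)=2\int_0^{\pi/3}\big(|F'|^2-F\cdot UF\big)dt.$$

Oddness also puts $F(0)$ on the line $\mathbb R(0,1,-1)$ and $F(\pi/3)$ on the line $\mathbb R(1,0,-1)$. These lines are the ranges of $M(0)$ and $M(\pi/3)$, because $q$ is odd and collision-free. Hence $F$ is an $H^1$ limit of smooth functions $Mu$ with $u$ constant near each endpoint. For such a function, Jacobi's identity holds:
$$|(Mu)'|^2-Mu\cdot UMu=|Mu'|^2+(Mu\cdot M'u)'.$$
For constant $v$, the function $|M(t)v|^2$ is even and $2\pi/3$-periodic. Its derivative $2Mv\cdot M'v$ therefore vanishes at $0$ and at $\pi/3$. So the boundary terms vanish, and $Q^q(f)\ge0$. ∎

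**Remark.** The hypothesis of Part 3 holds if $q$ vanishes only at $t=0,\pi$ and each line through the origin contains at most two other points of the curve. Three collinear bodies must then occupy positions $-v,0,v$, which happens only at multiples of $\pi/3$. So the three-body eight with strictly star-shaped lobes described in [CM] is unique among all solutions of that description, whether or not they are assumed to minimize the action.
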